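\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[all]{xy}
\usepackage[margin=1.15in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{tm}{Theorem}[subsection]
\newtheorem{lm}[tm]{Lemma}
\newtheorem{pr}[tm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[tm]{Remark}
\newtheorem{ex}[tm]{Example}
\newtheorem{setup}[tm]{Set-up}

\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cO}{\mathcal O}
\newcommand{\m}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\ov}{\overline}
\newcommand{\w}{\widetilde}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Rep}{Rep}

\title[The base of the compactified Hitchin morphism]{The base of the compactified Hitchin morphism\\ in arbitrary dimension}
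\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a family of projective manifolds of any dimension and a reductive group. We show that, after normalization and Stein factorization, the compactified Hitchin morphism is an equidimensional fibration over finite quotients of weighted projective spaces, with Lagrangian abelian varieties as general fibers. These quotients form a fiber bundle over the base of the family. No smoothness is assumed of the moduli space or of the base.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Our goal is Theorem \ref{main}. It strengthens M. de Cataldo's compactification theorem \cite[Theorem 3.1.1]{dC} for the Dolbeault moduli space $M$ of a smooth projective family $X/S$ and a reductive group $G$. That theorem extends the Hitchin morphism $M\to A$ to a projective morphism $\ov M\to\ov A$. For curves of genus at least two and connected $G$, the target is a bundle of weighted projective spaces and the Hitchin morphism is an integrable system. In higher dimension the morphism need not be surjective, and the dimension of $A_s$ can jump. Accordingly, the last part of de Cataldo's theorem, on orbifold fibrations and simultaneous resolution, assumes that $M$ and $A$ are smooth over $S$.

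We show that the picture for curves persists in every dimension, up to a finite group. The normalization $N$ of any irreducible component of $M_s$ has even dimension $2d$ and is an integrable system over $B=\Spec H^0(N,\cO)$. We have $B\cong\A^d/\Gamma$ with $\Gamma$ finite, and the graded ring $H^0(N,\cO)$ does not change when $X_s$ is deformed. We also remove the smoothness assumptions from the simultaneous resolution statement. Earlier work is discussed in Remark \ref{earlier}.

The paper is organized as follows. Proposition \ref{integrable} proves complete integrability, by comparing the degree of a Poisson bracket with its growth in the hyperk\"ahler metric. Proposition \ref{loctriv} shows that the singularities of $M_s$ are constant along $S$.

The structure of $B$ is determined in \S\S\ref{periods}--\ref{quot}. The periods of the Liouville form show that each singularity of $B$ is a cone (Proposition \ref{euler}) with positive tangent bundle (Proposition \ref{positive}). The orbifold version of Mori's theorem, due to C. Li and Z. Zhou, then applies. The proof of Theorem \ref{main} is completed in \S\ref{proof}.

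The examples of \S\ref{sharp} show that the theorem is sharp in three respects. Every finite group $\Gamma$ occurs. The base is not a diffeomorphism invariant of $X_s$. Its deformation invariance fails if one does not normalize.

\subsection{Notation}
Varieties are separated schemes of finite type over $\C$, possibly nonreduced. The normalization of a variety is that of its reduction. A \emph{cone} is the spectrum of a finitely generated, nonnegatively graded algebra whose degree zero part is $\C$. A finite morphism is \emph{quasi-\'etale} if it is \'etale in codimension one. Resolutions are the functorial ones of \cite[Chapter 3]{Ko2}. Derivations preserve the nilradical and lift to the normalization \cite{Se}. They also preserve the successive centers of a functorial resolution, because their local flows do, and so they lift to the resolution.

\section{The Hitchin morphism: review and complements}

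\subsection{The moduli space and its compactification}\label{review}

\begin{setup}\label{setup}
The group $G$ is complex reductive, $S$ is a variety, and $X\to S$ is smooth and projective with connected fibers. We denote by $M/S$ Simpson's moduli space of principal $G$-Higgs bundles of semiharmonic type \cite[\S9]{Si2}, and by $M\to A$ its Hitchin morphism.
\end{setup}

We recall the following from \cite[Proposition 2.2.2, Corollary 3.3.2, Theorem 3.1.1]{dC}. The variety $A$ is a relative cone over $S$. The morphism $M\to A$ is projective, and equivariant for the action of $\Gm$ that scales the Higgs field. There is a $\Gm$-linearized relatively ample line bundle on $M$, so $M$ is covered by $\Gm$-stable affine open sets. Let $M_o$ be the preimage of the vertex section of $A$. The compactification is the universal geometric quotient
\begin{equation}\label{cpt}
\ov M=\big((M\times\A^1)\setminus(M_o\times 0)\big)/\Gm,\qquad Z=(M\setminus M_o)/\Gm\subseteq\ov M .
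\end{equation}
It is projective over $S$. One defines $\ov A$ in the same way.

From now until the end of \S\ref{integr}, the base $S$ is a point. Choose an embedding $G\subseteq GL_n$. Choose also a morphism $C\to X$, surjective on fundamental groups, from a smooth projective curve of genus at least two. Let $M_n$ be the Dolbeault moduli space of $C$ for $GL_n$. We obtain a $\Gm$-equivariant morphism
\[
r:M\longrightarrow M_n .
\]
The non abelian Hodge homeomorphisms identify $r$ with the corresponding morphism of Betti moduli spaces, which is finite \cite[\S\S7, 9]{Si2}. Hence $r$ is finite.

The space $M_n$ is stratified by the ranks $n_i$ and the multiplicities of the stable summands $(E_i,\theta_i)$. Each stratum $\Sigma$ is locally closed and nonsingular for both the Dolbeault and the Betti structure. It is a free quotient, by a finite permutation group, of an open subset of the stable locus of $\prod M_{n_i}$. Thus it is hyperk\"ahler for the $L^2$-metric, with $I$ the Dolbeault and $J$ the Betti complex structure \cite{Hi1,Fu}. Up to a constant, its $I$-holomorphic symplectic form is
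\begin{equation}\label{liouville}
\sigma=d\lambda,\qquad \lambda\big((\dot A_i,\dot\theta_i)_i\big)=\sum_i\int_C\tr(\theta_i\wedge\dot A_i).
\end{equation}
Both forms have degree one for $\Gm$. The nilpotent Higgs bundles form an isotropic subvariety of $\Sigma$ \cite{La}.

\subsection{The symplectic form on a component}

Call a subset of $M$ or $M_n$ \emph{bi-algebraic} if it is Zariski closed for both structures. The irreducible components of a complex variety are the closures of the connected components of its set of topological manifold points. So the irreducible components of a bi-algebraic set are the same for both structures, and they are bi-algebraic. The next lemma is in the spirit of Verbitsky's work on trianalytic subvarieties \cite{Ve}.

\begin{lm}\label{strata}
Let $Y\subseteq M$ be irreducible and bi-algebraic. Then $\dim Y$ is even. There is a nonsingular open subset $Y^0$, with bi-algebraic complement of codimension at least two, which $r$ maps by a finite \'etale morphism onto a hyperk\"ahler submanifold of a stratum. If $Y$ is $\Gm$-stable, then so is $Y^0$.
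\end{lm}

\begin{proof}
Let $\Sigma$ be the stratum that contains a dense open subset of $r(Y)$. Let $Y_1\subseteq r(Y)\cap\Sigma$ be the set of points near which $r(Y)$ is a $C^\infty$ submanifold of $\Sigma$. This is the nonsingular locus of $r(Y)\cap\Sigma$ for either complex structure. Its tangent spaces are stable under $I$ and $J$, so it is hyperk\"ahler and of even dimension.

Let $Y_2\subseteq Y_1$ be the set of points with the maximal number of preimages in $Y$. Since $Y_1$ is normal, this is, for either structure, the open set over which $Y\to r(Y)$ is \'etale. Let $Y^0$ be its preimage. The complement of $Y^0$ is bi-algebraic. Its components have even dimension by what we just proved, so they have codimension at least two. The description of $Y^0$ in Dolbeault terms gives the last assertion.
\end{proof}

Let $N$ be the normalization of an irreducible component of $M$, and write $\dim N=2d$. Lemma \ref{strata} gives a $\Gm$-stable hyperk\"ahler open subset $N^0\subseteq N$ whose complement has codimension at least two.

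\begin{lm}\label{sympl}
The form $\lambda$ extends from $N^0$ to a regular form on a resolution $\w N$ of $N$. The form $\sigma$ is nondegenerate on $N_{\rm reg}$.
\end{lm}

\begin{proof}
Consider the local ring of a prime divisor of $\w N$. The direct sum morphism $\prod M_{n_i}\to M_n$ attached to $\Sigma$ is finite, and each $M_{n_i}$ is a good quotient of a scheme that carries a family of Higgs bundles. So after a finite extension of this discrete valuation ring, the generic stable summands extend to families $(E_i,\theta_i)$. The pull-back of $\lambda$ is then the Serre duality pairing of the $\theta_i$ with the Kodaira--Spencer classes of the $E_i$, and is regular. A pole cannot disappear after a finite extension, so $\lambda$ is regular along the divisor. Finally, $\sigma^d$ has no zero on $N^0$, hence none on $N_{\rm reg}$.
\end{proof}

\subsection{Complete integrability}\label{integr}

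Put $B=\Spec H^0(N,\cO)$ and let $h:N\to B$ be the natural morphism. This is the first half of the Stein factorization of $N\to A$, and also of the morphism from $N$ to the Hitchin base of $M_n$. Hence $B$ is a normal cone, and $h$ is projective and surjective with connected fibers.

\begin{pr}\label{integrable} {\rm ({\bf The Hitchin morphism is Lagrangian})}
The functions on $B$ Poisson commute on $N$. We have $\dim B=d$, and every fiber of $h$ has pure dimension $d$. Over a dense nonsingular open subset $B^\circ\subseteq B$, the morphism $h$ is smooth and its fibers are Lagrangian abelian varieties.
\end{pr}

\begin{proof}
We first recall Simpson's estimate \cite[proof of Lemma 2.7]{Si1}. Let $\theta$ be a Higgs field on $C$, with its harmonic metric and with eigenvalues $\mu_i$. At a maximum of $|\theta|$, the Bochner formula gives $|[\theta,\theta^*]|\le c_1|\theta|$. By linear algebra, $|\theta|^2-\sum|\mu_i|^2\le c_2|[\theta,\theta^*]|$. Thus $\sup|\theta|\le c_3(1+\sup|\mu_i|)$, where $c_3$ depends only on $C$ and $n$. In particular, for $x\in N^0$, the Higgs field of $t\cdot x$ has sup norm $O(|t|)$ in its own harmonic metric as $t\to\infty$.

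Let $f$ be a linear function of $\tr\theta^k\in H^0(C,K_C^k)$. The derivative of $\tr\theta^k$ along a harmonic tangent vector $(\dot A,\dot\theta)$ is $k\tr(\theta^{k-1}\dot\theta)$. Therefore the hyperk\"ahler norm of $df$ at $t\cdot x$ is $O(|t|^{k-1})$. Let $f'$ be a second such function, of degree $k'$. The Poisson tensor of the hyperk\"ahler manifold $N^0$ has constant norm, so
\[
|t|^{k+k'-1}\,|\{f,f'\}(x)|=|\{f,f'\}(t\cdot x)|=O(|t|^{k+k'-2}).
\]
It follows that $\{f,f'\}=0$. The ring $\cO(B)$ is algebraic over the ring generated by these functions, so it is Poisson commutative. In particular $\dim B\le d$.

Repeated use of Lemma \ref{strata} partitions the image of $N$ in $M$ into finitely many manifolds of dimension at most $2d$, each \'etale over a symplectic submanifold of a stratum. The nilpotent locus is isotropic in each of them. So the fiber of $h$ over the vertex has dimension at most $d$. By semicontinuity and the $\Gm$-action, the same holds for all fibers. This proves the assertions on dimensions.

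Let $B^\circ$ be a dense nonsingular open set over which $\w N$ is smooth, and let $f_1,\dots,f_d\in\cO(B)$ be coordinates at $b\in B^\circ$. The Hamiltonian vector fields $X_{f_i}$ are derivations of the normal variety $N$, so they lift to $\w N$. They commute and are tangent to the fiber $\w N_b$. They are independent along it, because the forms $\sigma(X_{f_i},\cdot)=df_i$ are. So $\w N_b$ is a Lagrangian abelian variety, on which the flows act transitively. The flows preserve the preimage of the singular locus of $N$. Hence this preimage misses the general fiber, and we shrink $B^\circ$ accordingly.
\end{proof}

\subsection{Local triviality over the base}\label{family}

We return to an arbitrary $S$. We call $U/S$ \emph{locally trivial} if for every closed point $u$, with image $s$, there is an isomorphism $\widehat\cO_{U,u}\cong\widehat\cO_{U_s,u}\,\widehat\otimes\,\widehat\cO_{S,s}$ over $\widehat\cO_{S,s}$. The definition for pairs is similar. By Artin approximation \cite{Ar}, such a family is a product \'etale locally on $U$. In particular it is flat.

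Let $\Lambda$ be a local Artin $\C$-algebra with residue field $\C$. The automorphisms of a trivial deformation over $\Lambda$ are the exponentials of derivations with coefficients in $\m_\Lambda$. In particular they lift along surjections of Artin algebras.

\begin{lm}\label{triv}\
\begin{enumerate}
\item Let a reductive group act on an affine variety $U$, and let $U_\Lambda$ be an equivariant deformation that is formally trivial at the points of the closed orbits. Then $U_\Lambda$ is equivariantly trivial. Every equivariant trivialization over a quotient of $\Lambda$ extends.
\item If $U/S$ is locally trivial, there is a canonical locally trivial family, finite over $U$, whose fibers are the normalizations of the $U_s$. It commutes with base change. The functorial resolutions of the fibers of a locally trivial pair fit together in the same way.
\end{enumerate}
\end{lm}

\begin{proof}
(1) By induction, suppose given an equivariant trivialization over a quotient of $\Lambda$ by an ideal of length one. The obstruction to extending it, ignoring the action, is an invariant element of the finite module $T^1(U)$. Since automorphisms lift, it vanishes wherever $U_\Lambda$ is formally trivial. Its support is closed, invariant, and contains no closed orbit, so it is empty. The extensions form an affine space under the derivations of $U$, and the reductive group has a fixed point in it.

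(2) Perform the construction on product charts. At a point of an overlap, and modulo each power of $\m_s$, the two formal trivializations differ by the exponential of a derivation. This automorphism preserves the nilradical of the fiber, its normalization, and the successive centers of its resolution. So the local constructions agree and glue; compare \cite[\S2]{BGL}.
\end{proof}

\begin{pr}\label{loctriv} {\rm ({\bf Constancy of singularities})}
The family $M/S$ and the pair $(\ov M,Z)/S$ are locally trivial.
\end{pr}

\begin{proof}
We adapt the formality argument of \cite{GM} and \cite[\S9]{Si3} to a varying complex structure. After an \'etale base change, $X/S$ has a section, and $M$ is the good quotient by $G$ of the space $\Rep$ of Higgs bundles framed along it \cite[\S9]{Si2}. Fix a point $x\in\Rep_s$ with closed orbit. The underlying Higgs bundle $(P,\theta)$ has a harmonic metric. The Lie algebra $L$ of smooth forms on $X_s$ with values in ${\rm ad}\,P$ carries the anticommuting differentials $D''=\bar\partial+\theta$ and $D'=\partial+\theta^*$. By \cite[Lemmas 2.1, 2.2]{Si1}, a form that is $D'$-exact and $D''$-closed is $D''D'$-exact, and the maps
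\begin{equation}\label{formal}
(L,D'')\longleftarrow(\ker D',D'')\longrightarrow (H,0),\qquad H=\ker D'/\im D',
\end{equation}
are quasi-isomorphisms.

Let $\m$ be the maximal ideal of $\widehat\cO_{S,s}$. The formal deformation of $X_s$ is given by a $(0,1)$-form with values in $T_{X_s}\widehat\otimes\m$. Let $\iota$ be the contraction with this form. The deformed Dolbeault differential on $(p,q)$-forms is $\bar\partial+[\partial,\iota]$, and integrability reads
\[
[\bar\partial,\iota]+\tfrac12[[\partial,\iota],\iota]=0 .
\]
This identity holds for bundle-valued forms as well. Put $\mathcal D=D''+[D',\iota]$, and note that $[\theta^*,\iota]=0$. For a local Artin $\widehat\cO_{S,s}$-algebra $\Lambda$, the deformations of $(P,\theta)$ to $X_\Lambda$ are then the gauge equivalence classes of elements $\eta\in L^1\otimes\m_\Lambda$ such that $\mathcal D+\eta$ has curvature zero.

The operator $\mathcal D$ anticommutes with $D'$. Its curvature, computed in a faithful representation, is
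\[
\mathcal D^2=-\big[D',\,[D'',\iota]+\tfrac12[[D',\iota],\iota]\big]=-[D',[\theta,\iota]]=D'(\iota\theta).
\]
Hence the curvature of $\mathcal D+\eta$ is $D'$-exact whenever $\eta$ is. By the Bianchi identity, its lowest order term in $\m$ is $D''$-closed. That term is therefore $D''D'$-exact, and can be removed by a $D'$-exact correction of $\eta$. By induction we find a $D'$-exact $\eta_0\in L^1\widehat\otimes\m$ such that $\mathcal D_0=\mathcal D+\eta_0$ is flat.

The differential $\mathcal D_0$ maps $\ker D'$ into $\im D'$, because each of $D''$, $[D',\iota]$ and $[\eta_0,\cdot]$ does. So we may tensor (\ref{formal}) with $\m_\Lambda$ and replace $D''$ by $\mathcal D_0$. The resulting maps are quasi-isomorphisms on the graded pieces of the $\m_\Lambda$-adic filtration. They therefore induce bijections on gauge classes of Maurer--Cartan elements \cite{GM,DR}, functorially in $\Lambda$. It follows that the deformation functor has the hull $\widehat\cO_{Q,0}\,\widehat\otimes\,\widehat\cO_{S,s}$, where $Q=\{\eta\in H^1:[\eta,\eta]=0\}$. The ring $\widehat\cO_{\Rep,x}$ is versal, so it is a power series ring over this hull.

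Thus $\Rep/S$ is formally trivial along all closed orbits, and in particular it is flat. Apply Lemma \ref{triv}(1) with the group $G$, over the rings $\cO_{S,s}/\m_s^k$, and take invariants. We find that $M/S$ is locally trivial. Apply it again, with the group $\Gm$, to stable affine open subsets of $M_s$. The quotient description (\ref{cpt}) then gives the assertion for $(\ov M,Z)$.
\end{proof}

\section{The base of the compactified Hitchin morphism}

\subsection{The statement}

\begin{tm}\label{main} {\rm ({\bf The compactified Hitchin fibration})}
In Set-up \ref{setup}, there is a $\Gm$-equivariant commutative diagram of projective $S$-varieties, compatible with base change,
\[
\xymatrix{\ov N\ar[r]\ar[d]_h&\ov M\ar[d]\\ \ov B\ar[r]&\ov A}
\]
with the following properties. We write $N$ and $B$ for the preimages of $M$ and $A$.
\begin{enumerate}
\item The horizontal morphisms are finite. For every $s\in S$, the variety $\ov N_s$ is the normalization of $\ov M_s$, and $\ov N_s\to\ov B_s\to\ov A_s$ is the Stein factorization.
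\item Each component of $\ov N_s$ has even dimension $2d$ and maps onto a $d$-dimensional component of $\ov B_s$. All the fibers are connected of pure dimension $d$. The general fiber is a Lagrangian abelian variety.
\item Each component of $B_s$ is isomorphic to $\A^d/\Gamma$ for a finite linear group $\Gamma$. Its closure in $\ov B_s$ is the quotient by $\Gamma$ of a weighted projective space.
\item \'Etale locally on $S$, the pair $(\ov B,B)$ is $\Gm$-equivariantly isomorphic to $(\ov B_s,B_s)\times S$. In particular, if $S$ is connected, the graded ring $H^0(N_s,\cO)$ is independent of $s$.
\item The pair $(\ov M,Z)$ is locally trivial over $S$, and $\ov M$, $Z$ and $\ov N$ are flat over $S$. There are smooth projective $S$-varieties mapping to $\ov M$ and to $Z$ that resolve all the reduced fibers. In the first one, the preimage of $Z$ is supported on a relative simple normal crossing divisor.
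\end{enumerate}
\end{tm}

\begin{rmk}\label{earlier} ({\bf Relation to earlier work})
For curves of genus at least two and connected $G$, parts (2)--(4) are classical, with $\Gamma$ trivial; they go back to Hitchin \cite{Hi2}. Part (5) is \cite[Theorem 3.1.1(6b)]{dC} without its assumption that $M$ and $A$ are smooth over $S$. Parts (3) and (4) give a target which is always a bundle of orbifolds and onto which $h$ is surjective; compare \cite[Theorem 3.1.1(5), (6a)]{dC}.

In higher dimension, Chen and Ng\^o \cite{CN} showed that the Hitchin morphism factors through a spectral base. For the study of its image, see \cite{HL,HLZ,PW1,PW2}. For abelian varieties, the moduli space is an orbifold Lagrangian fibration over a symmetric product \cite{BKU}. We do not know of a statement like (2), (3) or (4) in the literature for general $X$.

Proposition \ref{loctriv} is the Dolbeault case of a conjecture of Simpson \cite[Conjecture 9.3]{Si3}, who treated smooth points. For good moduli spaces of smooth stacks, local triviality is proved in \cite{dCFI}.

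The base of a projective Lagrangian fibration of a compact hyperk\"ahler manifold is a projective space, by the preprint \cite{OAI}; see also \cite{Liu}. Our total spaces are singular and noncompact, so \S\S\ref{periods}--\ref{quot} prove directly the local statement that we need. We have not compared this proof with those preprints, and we claim no priority for its method. It uses the special K\"ahler structure of the base \cite{Fr}. For the use of the Hodge bundle to obtain positivity of the tangent bundle of a nonsingular base, see \cite{BS}.
\end{rmk}

\subsection{Periods near a singular point of the base}\label{periods}

In \S\S\ref{periods}--\ref{quot}, the morphism $h:N\to B$ is the one of \S\ref{integr}, attached to a single component. We fix a singular point $b\in B$. In particular $d\ge2$.

Fix an integral K\"ahler form $\omega$ on $\w N$. It polarizes the weight one variation of Hodge structure $R^1h_*\mathbb Z$ on $B^\circ$. Let $\mathcal H$ be the associated flat bundle and $F\subset\mathcal H$ its Hodge subbundle. Let $\langle\,,\rangle$ be the flat Hermitian form, which is positive on $F$. The restrictions of $\lambda$ to the fibers define a section $\alpha$ of $F$. Its derivative along a vector $v$ is the class of $\sigma(\tilde v,\cdot)$, where $\tilde v$ lifts $v$. Hence
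\[
\rho:=\nabla\alpha:T_{B^\circ}\xrightarrow{\ \sim\ }F .
\]
We use $\rho$ to transfer the Hodge norm to $T_{B^\circ}$ and to its dual.

\begin{lm}\label{bounds}
The function $\|\alpha\|$, and the functions $\|df\|$ for $f\in\cO(B)$, are bounded near every point of $B$.
\end{lm}

\begin{proof}
The form $\lambda$ and the vector field $X_f$ are holomorphic on $\w N$, which is proper over $B$. So they are bounded for $\omega$ over compact subsets of $B$. The fibers have constant volume, and the Hodge norm is a multiple of the $L^2$-norm. This bounds $\alpha$. Up to sign, $df$ is the functional on $F$ that takes a holomorphic one-form $\eta$ on a fiber to the constant $\eta(X_f)$. Integrating $|\eta(X_f)|^2\le|\eta|^2|X_f|^2$ over the fiber bounds $df$.
\end{proof}

Let $Y^\circ\to B^\circ$ be a connected Galois \'etale cover, with group $\Pi$, that trivializes the local system modulo $3$. Extend it to a projective morphism $\mu:Y\to B$, where $Y$ is a nonsingular $\Pi$-variety and $D=Y\setminus Y^\circ=\bigcup D_j$ is a simple normal crossing divisor. We may assume that $\m_b\cO_Y$ is invertible. Let $E\subseteq D$ be the reduced fiber over $b$. The local monodromies are unipotent, and we keep the notation $F\subset\mathcal H$ for the canonical extensions to $Y$. The bundle $F$ is nef on complete curves \cite{Ka,FF}, and $\mathcal H/F\cong F^\vee$.

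The nilpotent orbit theorem \cite{Sc} gives the following description near a point $y\in Y$, where $D=\{y_1\cdots y_k=0\}$. There are flat multivalued coordinates $(u,u')\in\C^d\times\C^d$ on $\mathcal H$, with $u$ single valued, in which the Hermitian form is $\im({}^t\bar u\,u')$ and
\[
F=\{u'=\tau u\},\qquad \tau=\tau_0+\sum_{j=1}^k\frac{\log y_j}{2\pi i}\,\tau_j .
\]
Here $\tau_0$ is a holomorphic symmetric matrix, and $\tau_1,\dots,\tau_k$ are constant, real, symmetric and positive semidefinite. The matrix $\im\tau$ is bounded below by some $\epsilon>0$ and grows at most logarithmically. The pair $(u,u'-\tau u)$ is a system of holomorphic fiber coordinates on the canonical extension.

Write $\alpha=(a,\tau a)$ in the flat coordinates. Since $\|\alpha\|^2={}^t\bar a(\im\tau)a$ is bounded, the vector $a=(a_1,\dots,a_d)$ is holomorphic across $D$. The fact that $\nabla\alpha$ lies in $F$ reads
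\begin{equation}\label{dtau}
d\tau\cdot a=0 .
\end{equation}
The map $\rho$ extends to $da:T_Y\to F$. We use it to identify $F^\vee$ with the subsheaf of $\Omega^1_Y$ spanned by the $da_l$. If $f\in\cO(B)$ and $df=\sum f_l\,da_l$, then the $f_l$ grow at most logarithmically by Lemma \ref{bounds}, so they are holomorphic. We thus have maps, bijective on $Y^\circ$,
\begin{equation}\label{sandwich}
\mu^*\Omega^1_B\longrightarrow F^\vee\longrightarrow\Omega^1_Y .
\end{equation}

\begin{lm}\label{beta}
On an analytic neighborhood of $E$ there is a unique section $\beta$ of $\mathcal H$ that vanishes on $E$ and satisfies $\nabla\beta=\nabla\alpha$. If the neighborhood is small enough, the zero set of $\beta$ is $E$.
\end{lm}

\begin{proof}
The Levi form of $\|\alpha\|^2=\langle\alpha,\alpha\rangle$ is $\langle\nabla\alpha,\nabla\alpha\rangle\ge\epsilon|da|^2$. So $\|\alpha\|^2$ extends to a locally bounded plurisubharmonic function $K$ on $Y$, and $K-\epsilon|a|^2$ is plurisubharmonic in each chart. The function $K$ is constant on each component of the compact set $E$. Hence $-|a|^2$ is plurisubharmonic there, and $a$ is locally constant on $E$.

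Let $y\in E$ and $a^0=a(y)$. Taking residues in (\ref{dtau}) gives $\tau_ja^0=0$ for $j\ge1$. So $(a^0,\tau_0(y)a^0)$ is a single valued flat section. Subtract it from $\alpha$ to define $\beta$. The holomorphic coordinates of $\beta$ are $\hat a=a-a^0$ and $p=(\tau_0-\tau_0(y))a^0$. By (\ref{dtau}) they satisfy
\begin{equation}\label{dp}
dp+d\tau\cdot\hat a=0 .
\end{equation}
As $\hat a$ vanishes on $E$, this shows that $p$ is constant on each component of $E$ through $y$. So $p$ vanishes on $E$ too. A flat section that vanishes at a point of $E$ is zero, which gives uniqueness and hence gluing. By (\ref{sandwich}), the morphism $\mu$ is locally constant on $\{\hat a=0\}$, which gives the last assertion.
\end{proof}

The ideal of $\beta$ is cosupported on the projective variety $E$, so it is algebraic. All our constructions commute with further blow-ups. We may therefore assume that this ideal is $\cO(-\Delta)$, where $\Delta=\sum c_jD_j$ is $\Pi$-invariant with support $E$. In a chart, put $y^c=\prod y_j^{c_j}$ and write $(\hat a,p)=y^c(a',p')$, so that $(a',p')$ has no zero. Equation (\ref{dp}) becomes
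\begin{equation}\label{dpp}
dp'+d\tau_0\cdot a'+\sum_{j\ge1}\Big(c_jp'+\frac{\tau_ja'}{2\pi i}\Big)\frac{dy_j}{y_j}=0 .
\end{equation}
Hence the $j$-th bracket vanishes on $D_j$. In particular \emph{$a'$ has no zero on $E$}.

\subsection{An Euler vector field}

\begin{lm}\label{nef}
The divisor $-\Delta$ is $\mu$-nef.
\end{lm}

\begin{proof}
Let $C$ be the normalization of a curve in $E$. The section $\beta$ spans a line subbundle $\cO(\Delta)\subset\mathcal H$. If $p'$ does not vanish identically on $C$, then $\cO(\Delta)|_C$ maps nontrivially to $(\mathcal H/F)|_C=F^\vee|_C$, and so $\Delta\cdot C\le0$.

Suppose that $p'=0$ on $C$. Let $J$ index the components of $D$ that contain the curve, and let $\tau_C$ be $\tau$ with the terms $j\in J$ omitted. By (\ref{dpp}), along $C$ we have $\tau_ja'=0$ for $j\in J$, and $d\tau_C\cdot a'=0$. Away from the other components of $D$, put
\[
\psi={}^t\ov{a'}\,(\im\tau_C)\,a'.
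\]
This function is positive, because $\im\tau_C\ge\epsilon$ on $\bigcap_{j\in J}\ker\tau_j$. It is the limit of $\langle\beta,\beta\rangle/|y^c|^2$ along analytic arcs not contained in $D$. So it defines a metric on $\cO(\Delta)|_C$ outside a finite set, independent of the chart.

Put $w=(a',\tau_Ca')$, so that $\psi=\langle w,w\rangle$. Its derivative in a coordinate on $C$ is $\dot w=(\dot a',\tau_C\dot a')$. The Hermitian form is thus positive on the span of $w$ and $\dot w$, and $\log\psi$ is subharmonic by the Cauchy--Schwarz inequality. At the omitted points $\psi$ grows at most logarithmically, so $\log\psi$ extends subharmonically. Hence $\Delta\cdot C\le0$ again.
\end{proof}

Let $R=\sum r_jD_j$ be the divisor of $\det\rho$, so that $\cO(R)=\omega_Y\otimes\det F$. The map $\rho$ sends $T_Y(-\log D)$ into $F(-\Delta)$, whence $r_j+1\ge dc_j$. Let $E^*\subseteq E$ be the sum of the components for which equality holds. Then
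\[
R-d\Delta=P-E^*,
\]
where $P$ is effective and has no component in common with $E^*$.

\begin{lm}
The divisor $E^*$ is not zero.
\end{lm}

\begin{proof}
Write $\m_b\cO_Y=\cO(-\Delta_0)$, and choose $m$ with $m\Delta\ge\Delta_0$. Both $-\Delta$ and $-\Delta_0$ are $\mu$-nef. Replacing one factor at a time, we get
\[
m^d\,\Delta\cdot(-\Delta)^{d-1}\ge\Delta_0\cdot(-\Delta_0)^{d-1}=\deg\mu\cdot{\rm mult}_bB>0 .
\]
So $(-\Delta)^{d-1}\cdot D_j>0$ for some $D_j\subseteq E$.

Cover $D_j$ by open subsets of $Y$ on each of which a coordinate $g_i$ of $\hat a$ generates $\cO(-\Delta)$. Since $dg_i\in F^\vee$, each form $dg_{i_1}\wedge\dots\wedge dg_{i_d}$ vanishes along $R$. If $r_j\ge dc_j$, then $d\log g_{i_1}\wedge\dots\wedge d\log g_{i_d}$ has no pole along $D_j$. But its residue is
\[
c_j\,d\log(g_{i_2}/g_{i_1})\wedge\dots\wedge d\log(g_{i_d}/g_{i_{d-1}})\big|_{D_j}.
\]
Up to a nonzero constant, this \v Cech cocycle represents $c_1(\Delta)^{d-1}\in H^{d-1}(D_j,\Omega^{d-1})$, which is not zero. Therefore $D_j\subseteq E^*$.
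\end{proof}

Fix a component $D_j$ of $E^*$ and put $c=c_j$. Let $\fa_k\subseteq\cO(B)$ be the ideal of functions of order at least $k$ along $D_j$, and put $V=\Spec\bigoplus_k\fa_k/\fa_{k+1}$.

\begin{pr}\label{euler} {\rm ({\bf Each singularity of $B$ is a cone})}
There is a derivation $\xi$ of $\cO(B)$ that preserves each $\fa_k$ and acts on $\fa_k/\fa_{k+1}$ as multiplication by $k/c$. The scheme $V$ is a normal cone, and the analytic germs $(B,b)$ and $(V,0)$ are isomorphic.
\end{pr}

\begin{proof}
On a component $D_i$ of $E$, the vector field $y_i\partial_{y_i}$ is a section of $T_Y(-\log D)|_{D_i}$ that does not depend on coordinates. Its image under $\rho/c_i$ in $F(-\Delta)|_{D_i}$ is the class of the local section with coordinates $\hat a$. These classes therefore define a $\Pi$-invariant section $e$ of $F(-\Delta)|_{E^*}$.

The kernel of $F(P-\Delta)\to F(P-\Delta)|_{E^*}$ is
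\[
\omega_Y\otimes\det F\otimes F\otimes\cO(-(d+1)\Delta).
\]
This is the direct image, from the bundle $\PP(F)$ of quotient lines, of $\omega_{\PP(F)}\otimes(\cO(1)\otimes\cO(-\Delta))^{d+1}$. The line bundle $\cO(1)\otimes\cO(-\Delta)$ is nef over $B$ by Lemma \ref{nef}, and it is ample on the general fiber. By the relative Kawamata--Viehweg theorem, and since $B$ is affine, the kernel has no $H^1$. So $e$ lifts to a section of $F(P-\Delta)$, which we make $\Pi$-invariant by averaging. Through $\rho$, this section is a vector field $\xi$ on $B^\circ$.

Suppose that $D_i$ dominates a divisor of $B$, with ramification index $m$. Then $c_i=0$, and $r_i\le m-1$ by (\ref{sandwich}). For $f\in\cO(B)$, the function $\xi(f)$ has a pole of order at most $r_i<m$ along $D_i$. As it comes from $B$, it has no pole. Since $B$ is normal, $\xi$ is a derivation of $\cO(B)$.

At the generic point of $D_j$, the map $T_Y(-\log D)\to F(-\Delta)$ is an isomorphism. There $\xi\equiv c^{-1}y_j\partial_{y_j}$ modulo $y_jT_Y(-\log D)$. This proves the first assertion.

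The eigenspaces of $\xi$ split the filtration of each ring $\cO(B)/\fa_k$, compatibly with products. The $\fa_k$ define the $\m_b$-adic topology, by Izumi's theorem \cite{Iz}. Hence $\widehat\cO_{B,b}\cong\prod_k\fa_k/\fa_{k+1}$. It follows that $V$ is of finite type and normal, and Artin approximation gives the isomorphism of germs.
\end{proof}

\subsection{Positivity of the tangent bundle of the cone}

We use the following form of the negativity lemma.

\begin{lm}\label{neg}
Let $g:U'\to U$ be projective and generically finite, with $U'$ nonsingular and $U$ normal, algebraic or analytic. Assume that every component of $U'$ maps onto $U$. Let $\mathcal E$ be a vector bundle on $U'$ with $g$-nef dual. A meromorphic section of $\mathcal E$ whose poles lie over a subset of codimension two is holomorphic.
\end{lm}

\begin{proof}
After blowing up, the section spans a line subbundle $\cO(\Theta)$, where $\Theta$ is its divisor. Then $-\Theta$ is $g$-nef, and the negative part of $\Theta$ is exceptional. Apply \cite[Lemma 3.39]{KM} to the Stein factorization of $g$. Its proof, by reduction to surfaces, also works for projective morphisms of analytic spaces.
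\end{proof}

We first transfer (\ref{sandwich}) to the cone $V$.

\begin{lm}\label{cone}
There are a nonsingular $\Gm$-variety $V'$, an equivariant projective generically finite surjection $g:V'\to V$, an invariant morphism $q:V'\to E$, and an equivariant factorization
\[
g^*\Omega^1_V\longrightarrow\mathcal E\longrightarrow\Omega^1_{V'}
\]
of the natural map. Here $\mathcal E$ is $q^*F^\vee$, linearized so that local sections of $F^\vee$ have degree $c$.
\end{lm}

\begin{proof}
Let $\mathcal B=\Spec\bigoplus_{k\in\mathbb Z}\fa_kt^{-k}$, where $t$ has degree $-1$. This is a normal variety. It is the union of $B\times\Gm$ and the divisor $V=\{t=0\}$. Let $\mathcal Y$ be a $\Pi\times\Gm$-equivariant resolution of the closure of $Y\times\Gm$ in $Y\times_B\mathcal B$, and let $q:\mathcal Y\to Y$ be the projection.

Extend $\ord_{D_j}$ to the Gauss valuation of $\C(Y)(t)$ that gives $t$ the value one. It restricts to $\ord_V$ on $\C(B)(t)$. So it is the valuation of a divisor $V'\subset\mathcal Y$ that dominates $V$, and we may assume $V'$ nonsingular. By Galois theory, the other divisors that dominate $V$ are its $\Pi$-conjugates.

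Along all these divisors, $q^*\Delta$ has coefficient $c$. Lemma \ref{neg}, applied to the section $t^{-c}$ of $q^*\cO(\Delta)$, shows that the functions $\hat a_l/t^c$ are holomorphic. If $f\in\fa_k$, then $df$ has order at least $k$ along $D_j$ as a logarithmic form. Hence it has order at least $k-c$ as a section of $F^\vee$, and the same holds along the conjugates of $D_j$. By Lemma \ref{neg}, the section $t^{c-k}df=\sum f'_l\,da_l$ of $q^*F^\vee$ is holomorphic.

Near a general point of $V'$ the function $t$ is a coordinate, and $d(f/t^k)\equiv\sum f'_l\,d(\hat a_l/t^c)$ modulo $dt$. Restrict this identity to $V'$. The functions $f/t^k$ span $\cO(V)$, so we obtain the factorization, whose second map sends $da_l$ to $d(\hat a_l/t^c)|_{V'}$.
\end{proof}

Let $\mathcal V$ be the canonical smooth Deligne--Mumford stack over the open subset of $V$ where the singularities are quotient singularities. It is isomorphic to $V$ over $V_{\rm reg}$, and $\Gm$ acts on it. On $[\mathcal V/\Gm]$, let $\mathcal L$ be the line bundle such that functions of degree $k$ are sections of $\mathcal L^k$. Let $\mathcal T$ be the descent of the tangent bundle of $\mathcal V$.

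\begin{pr}\label{positive}
For every smooth projective curve $C$ and every morphism $C\to[\mathcal V/\Gm]$ with $\deg\mathcal L|_C\ge0$, the pull-back of $\mathcal T\otimes\mathcal L^{-c}$ is nef.
\end{pr}

\begin{proof}
Let $\mathcal G\subseteq\mathcal T^\vee|_C$ be the maximal destabilizing subbundle, let $\kappa$ be its slope, and put $\delta=\deg\mathcal L|_C$. We must show that $\kappa\le-c\delta$.

The morphism gives a $\Gm$-torsor over $C$ and a section of the associated bundle with fiber $\mathcal V$. The orbifold charts along this section glue to a complex manifold $U\supset C$, \'etale over that bundle, with a submersion $U\to C$. The conormal bundle of $C$ in $U$ is $\Omega^1_{U/C}|_C=\mathcal T^\vee|_C$. Let $\w U$ be the blow-up of $U$ along $C$. Its exceptional divisor is $\PP=\Proj\Sym(\mathcal T^\vee|_C)$, with conormal bundle $\cO(1)$.

Twist $g:V'\to V$ by the torsor, pull it back to $\w U$, and resolve the dominant components. We get a projective generically finite morphism $U'\to\w U$. Lemma \ref{cone} gives maps
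\[
\Omega^1_{U/C}\big|_{U'}\xrightarrow{\ \phi\ }\mathcal E'\longrightarrow\Omega^1_{U'/C},\qquad\mathcal E'=q^*F^\vee\otimes\mathcal L^{-c},
\]
whose composition is the pull-back of forms. At first $\phi$ is defined only over $V_{\rm reg}$. It is holomorphic everywhere by Lemma \ref{neg} for $U'\to U$.

Let $\PP_i\subset U'$ be the divisors that dominate $\PP$, with ramification indices $e_i$. Let $\nu\ge0$ be the minimum of $\ord_{\PP_i}\phi(\eta)/e_i$, over all $i$ and all local sections $\eta$ of $\Omega^1_{U/C}$ with $\eta|_C\in\mathcal G$. We claim that
\begin{equation}\label{nu}
\nu<1 .
\end{equation}
Indeed, near a general point of $\PP_i$, the fiber coordinates of $U/C$ pull back to $z^{e_i}(1,u_2,\dots,u_d)$, where $z,u_2,\dots,u_d$ are fiber coordinates on $U'$. If $\eta|_C\ne0$, the coefficient of $dz$ in the pull-back of $\eta$ has order $e_i-1$. Since the pull-back factors through $\phi$, we get $\ord_{\PP_i}\phi(\eta)\le e_i-1$.

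Choose $m>0$ with $m\nu\in\mathbb Z$. For sections $\eta_1,\dots,\eta_m$ as above, $\phi(\eta_1)\otimes\dots\otimes\phi(\eta_m)$ is a holomorphic section of $\mathcal E'^{\otimes m}(-m\nu\PP)$, by Lemma \ref{neg} for $U'\to\w U$. By (\ref{nu}), its restriction to $\PP_i$ is zero if some $\eta_l$ vanishes on $C$. So on a divisor $\PP_i$ where the minimum is attained, we get a nonzero map
\[
\mathcal G^{\otimes m}\longrightarrow\mathcal E'^{\otimes m}\otimes\cO(m\nu).
\]
Restrict it to any curve through a general point of $\PP_i$. The source is semistable, and subsheaves of $(F^\vee)^{\otimes m}$ have degree at most zero. Let $\mathfrak f$ be the class of a fiber of $\PP\to C$. Comparing slopes, we see that
\[
\nu\,c_1(\cO(1))-(\kappa+c\delta)\,\mathfrak f
\]
is nonnegative on every curve through a general point of $\PP$. By \cite{BDPP} this class is pseudoeffective. A line subsheaf of $\Sym^k(\mathcal T^\vee|_C)$ has degree at most $k\kappa$. Pseudoeffectivity therefore forces $\kappa+c\delta\le\nu\kappa$. By (\ref{nu}) we conclude that $\kappa\le-c\delta/(1-\nu)\le-c\delta$.
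\end{proof}

\subsection{The base is a finite quotient of affine space}\label{quot}

We use the following result, in the form obtained at the end of its proof.

\begin{tm}\label{mori} {\rm (Li--Zhou \cite[Theorem 1.3]{LZ})}
Let $\mathcal P$ be a connected complex orbifold with projective coarse space and ample tangent bundle. Then there is a finite \'etale morphism from a weighted projective stack onto $\mathcal P$.
\end{tm}

\begin{pr}\label{base}
There is an isomorphism $B\cong\A^d/\Gamma$, where $\Gamma$ is a finite linear group and $\A^d\to B$ is quasi-\'etale. After an isogeny, the action of $\Gm$ lifts to a linear action on $\A^d$ that has positive weights and commutes with $\Gamma$.
\end{pr}

\begin{proof}
Let $B'\subset B$ be the closed set of points that are not quotient singularities. Suppose that it is not empty. The derivations of $B$ are tangent to $B'$. Choose a point $b$ near which $B'$ is nonsingular of dimension $k$ and the derivations span a subbundle of $T_{B'}$. The vector field $\xi$ of Proposition \ref{euler} restricts to a section of this subbundle. It vanishes at $b$, and its linear part on $T_bB'$ is invertible. Hence the subbundle is all of $T_{B'}$.

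Let $V$ be the cone attached to $b$. The values of its derivations at the vertex span a space of dimension $k$. If $k>0$, there are a homogeneous derivation $\partial$ and a homogeneous function $x$ with $\partial x=1$. Then $\partial$ has negative degree, so it is locally nilpotent, and $\cO(V)=(\ker\partial)[x]$. By induction $V=V_0\times\A^k$ as cones.

The locus of non-quotient singularities of $V$ has dimension $k$, and it is stable under $\Gm$ and under translations. So it is $0\times\A^k$. The coordinate vector fields of $\A^k$ lift to the quasi-\'etale charts of $\mathcal V$. Hence the projection of each chart to $\A^k$ is smooth. It follows that $V_0\setminus0$ has quotient singularities, and that its canonical stack $\mathcal V_0$ satisfies $\mathcal V=\mathcal V_0\times\A^k$. Also $d_0=\dim V_0\ge2$, since $V_0$ is normal and singular.

The stack $\mathcal P=[\mathcal V_0/\Gm]$ is smooth, with coarse space $\Proj\cO(V_0)$, and $\mathcal L$ is ample on it. Its tangent bundle is a quotient of $\mathcal T|_{\mathcal P}$, so it is ample by Proposition \ref{positive}. Divide $\Gm$ by the kernel of its action on $V_0$, and apply Theorem \ref{mori}. The pull-back of the torsor $\mathcal V_0\to\mathcal P$ to the weighted projective stack belongs to a nontrivial line bundle, so it is a quotient of $\A^{d_0}\setminus0$ by a finite cyclic group. Thus $\A^{d_0}\setminus0$ is a finite \'etale cover of $\mathcal V_0$. Being simply connected, it is a Galois cover. Taking global functions, we see that $V_0$ is a finite quotient of $\A^{d_0}$. This contradicts $b\in B'$.

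So $B$ has a quotient singularity at its vertex. Because $B$ is a cone, $\Gamma=\pi_1(B_{\rm reg})$ is the local fundamental group of $B_{\rm reg}$ at the vertex, and is finite. The normalization of $B$ in the universal cover of $B_{\rm reg}$ is nonsingular at its only point over the vertex. The action of $\Gm$ lifts to it after an isogeny and commutes with $\Gamma$. A cone that is nonsingular at its vertex is an affine space, and the reductive group $\Gamma\times\Gm$ acts linearly in suitable coordinates.
\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{proof}

\begin{proof}
By Proposition \ref{loctriv} and Lemma \ref{triv}(2), the normalizations of the $M_s$ form a locally trivial family $N/S$, finite over $M$, to which the action of $\Gm$ lifts. Define $\ov N$ by (\ref{cpt}) with $N$ in place of $M$. It is finite over $\ov M$ and flat over $S$, and its fibers are the normalizations of the $\ov M_s$. The same two results, applied to $(\ov M,Z)$ and to $Z$, give the simultaneous resolutions. This proves (5).

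Let $\mathcal R=\bigoplus_k\mathcal R_k$ be the direct image of $\cO_N$ on $S$, graded by $\Gm$. Put
\[
B=\Spec_S\mathcal R,\qquad\ov B=\Proj_S\mathcal R[z],\qquad\deg z=1 .
\]
Since $N\to A$ is proper, these are finite over $A$ and $\ov A$. This defines the diagram. It remains to see that $\mathcal R$ commutes with base change and is locally constant.

\emph{Claim.} For $\Lambda=\cO_{S,s}/\m_s^k$, the $\Lambda$-algebra $H^0(N_\Lambda,\cO)$ is a trivial deformation of $H^0(N_s,\cO)$.

We treat one component at a time, and so assume $N_s$ connected. By Proposition \ref{base}, we have $\Spec H^0(N_s,\cO)=\A^d/\Gamma$. Let $N^\sharp$ be the normalization of the main component of $N_s\times_{\A^d/\Gamma}\A^d$. Then $H^0(N^\sharp,\cO)=\C[x_1,\dots,x_d]$. Since the fibers in Proposition \ref{integrable} all have dimension $d$, the $\Gamma$-cover $N^\sharp\to N_s$ is quasi-\'etale.

By Lemma \ref{sympl}, the form $\sigma^d$ trivializes the canonical sheaf of $N^\sharp$ and is regular on a resolution. By Grauert--Riemenschneider vanishing, $H^1(N^\sharp,\cO)$ is then $H^1$ of the canonical bundle of the resolution. Koll\'ar's theorem \cite[Theorem 2.1]{Ko1} shows that it is a torsion free $\C[x]$-module.

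The deformation $N_\Lambda$ is glued from trivial ones by exponentials of derivations. Derivations lift uniquely to quasi-\'etale covers. So $N^\sharp$ has a flat deformation $N^\sharp_\Lambda$, with an action of $\Gamma$, whose quotient is $N_\Lambda$.

Choose $d$ functions on $A_s$ that form a Noether normalization of the image of $N_s$. Lift them to the affine scheme $A_\Lambda$. They define a proper morphism $f:N^\sharp_\Lambda\to\A^d_\Lambda$. By Proposition \ref{integrable} it is smooth over a dense open set, and over that set $f_*\cO$ commutes with base change. Let $\Lambda'\to\Lambda''$ be a surjection of quotients of $\Lambda$, with kernel of length one. We have an exact sequence of $\C[f_1,\dots,f_d]$-modules
\[
0\to H^0(N^\sharp,\cO)\to H^0(N^\sharp_{\Lambda'},\cO)\to H^0(N^\sharp_{\Lambda''},\cO)\to H^1(N^\sharp,\cO).
\]
The last map vanishes generically and has torsion free target, so it is zero. Hence the $x_i$ lift to functions on $N^\sharp_\Lambda$, and by averaging they lift $\Gamma$-equivariantly. By induction on the length, $\Lambda[x]\to H^0(N^\sharp_\Lambda,\cO)$ is an isomorphism. Taking $\Gamma$-invariants proves the Claim.

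Now take $S$ affine, and cover $N$ by finitely many $\Gm$-stable affine open sets. Each graded piece of the \v Cech complex of $\cO_N$ is a bounded complex of flat $\cO(S)$-modules. Its cohomology is finitely generated, because $N$ is proper over the relative cone $A$. By the Claim, every section on $N_s$ lifts to all infinitesimal neighborhoods. The theorem on cohomology and base change shows that each $\mathcal R_k$ is locally free and commutes with base change. This proves (1), and the compatibility of the diagram with base change.

By Lemma \ref{triv}(1), the trivializations in the Claim can be chosen graded, and compatible as $k$ varies. So $\mathcal R\otimes\widehat\cO_{S,s}\cong H^0(N_s,\cO)\otimes\widehat\cO_{S,s}$ as graded algebras. These algebras are finitely presented, so Artin approximation gives such an isomorphism on an \'etale neighborhood of $s$. This proves (4).

Over $B_s$, assertion (2) is Proposition \ref{integrable}. The fiber over a boundary point $[b]$ is the quotient of $h^{-1}(b)$ by the finite stabilizer of $b$ in $\Gm$. So it is also connected of pure dimension $d$.

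Finally, (3) follows from Proposition \ref{base}. If the isogeny there has degree $m$ and the weights are $w_1,\dots,w_d$, then the component of $\ov B_s$ is $\PP(m,w_1,\dots,w_d)/\Gamma$.
\end{proof}

\subsection{Sharpness of the theorem}\label{sharp}

\begin{ex}\label{groups} ({\bf Every finite group occurs})
Let a finite group $\Gamma$ act faithfully by group automorphisms on an abelian variety $T$. Let it also act freely on a simply connected projective manifold $Y$, which exists by the Godeaux--Serre construction. Take $X=(T\times Y)/\Gamma$ and $G=GL_{|\Gamma|}$.

Consider a representation of $\pi_1(X)$ induced from a general character of $\pi_1(T)$. Its restriction to $\pi_1(T)$ is a sum of distinct characters, permuted simply transitively by $\Gamma$. Nearby representations have the same property, so they are induced as well. The induced representations thus form a component of $M$. Its normalization is $({\rm Pic}^0(T)\times H^0(T,\Omega^1))/\Gamma$, and its base is $H^0(T,\Omega^1)/\Gamma$.

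After replacing $T$ by $T\times T$, the group contains no reflections. It is then the fundamental group of the nonsingular locus of the base. If it is not abelian, the compactified base is not a weighted projective space.
\end{ex}

\begin{ex} ({\bf The base is not a diffeomorphism invariant})
The topological space $M_s$ depends only on $\pi_1(X_s)$, so one might hope that the same holds for $B_s$. This is false. In Example \ref{groups}, take $T=(\C/\mathbb Z[\zeta])^2$, where $\zeta$ is a primitive cube root of unity. Let $\Gamma=\mathbb Z/3$ act by $(\zeta,\zeta)$, or by $(\zeta,\zeta^2)$. Complex conjugation on the second factor shows that the two manifolds $X$ are diffeomorphic. In both cases the component above is the only one of positive dimension, because $\pi_1(X)$ has finitely many characters and its other irreducible representations are induced. The two bases are the cyclic quotients $\frac13(1,1)$ and $\frac13(1,2)$. Only the second is Gorenstein.
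\end{ex}

\begin{ex} ({\bf The normalization is needed})
Let $C$ be a curve of genus $g\ge3$, and take $X=C\times C$ and $G=SL_2$. Then $M_{\rm red}$ is the union of the locus $M'$ of reducible objects and of subvarieties $M_{i,\chi}$, $i=1,2$. Here $M_{i,\chi}$ consists of the pull-backs from the $i$-th factor, twisted by a two-torsion line bundle $\chi$ from the other factor. For fixed $i$, these are pairwise disjoint copies of the $SL_2$ moduli space of $C$.

We count the functions of degree two on $M_{\rm red}$. The linear forms on $A=H^0(X,\Sym^2\Omega^1)$ give $g^2+2(3g-3)$ independent ones. Any function of degree two restricts to a linear form on $H^0(K_C^2)$ on each $M_{i,\chi}$, and to a quadratic form on $H^0(K_C)^{\oplus2}$ on $M'$.

If $C$ is not hyperelliptic, then $\Sym^2H^0(K_C)\to H^0(K_C^2)$ is surjective by Noether's theorem. So the linear form on $M_{i,\chi}$ is determined by the restriction to $M'$, and does not depend on $\chi$. Hence there are no further functions.

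If $C$ is hyperelliptic, choose a nonzero linear form on $H^0(K_C^2)$ that kills all squares of one-forms, and pull it back by restriction to the first factor. The resulting function vanishes on $M'$ and on all $M_{2,\chi}$. Its support is the disjoint union of the $M_{1,\chi}$, so it is a sum of $2^{2g}$ regular functions, one supported on each. These do not come from $A$. Thus the graded ring $H^0(M_{\rm red},\cO)$ jumps along the hyperelliptic locus, and Theorem \ref{main}(4) fails with $M_{\rm red}$ in place of $N$.
\end{ex}

\begin{thebibliography}{BDPP}

\bibitem[Ar]{Ar} M. Artin, \emph{Algebraic approximation of structures over complete local rings}, Publ. Math. IH\'ES 36 (1969).

\bibitem[BGL]{BGL} B. Bakker, H. Guenancia, C. Lehn, \emph{Algebraic approximation and the decomposition theorem for K\"ahler Calabi--Yau varieties}, Invent. Math. 228 (2022).

\bibitem[BS]{BS} B. Bakker, C. Schnell, \emph{A Hodge-theoretic proof of Hwang's theorem on base manifolds of Lagrangian fibrations}, arXiv:2311.08977.

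\bibitem[BKU]{BKU} B. Bolognese, A. K\"uronya, M. Ulirsch, \emph{$P=W$ phenomena on abelian varieties}, arXiv:2303.03734.

\bibitem[BDPP]{BDPP} S. Boucksom, J.-P. Demailly, M. P\u aun, T. Peternell, \emph{The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension}, J. Algebraic Geom. 22 (2013).

\bibitem[CN]{CN} T.-H. Chen, B. C. Ng\^o, \emph{On the Hitchin morphism for higher-dimensional varieties}, Duke Math. J. 169 (2020).

\bibitem[dC]{dC} M. A. de Cataldo, \emph{Projective compactification of Dolbeault moduli spaces}, arXiv:1812.07086.

\bibitem[dCFI]{dCFI} M. A. de Cataldo, A. Fernandez Herrero, A. Ib\'a\~nez N\'u\~nez, \emph{Relative \'etale slices and cohomology of moduli spaces}, arXiv:2307.00350.

\bibitem[DR]{DR} V. Dolgushev, C. Rogers, \emph{A version of the Goldman--Millson theorem for filtered $L_\infty$-algebras}, J. Algebra 430 (2015).

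\bibitem[Fr]{Fr} D. Freed, \emph{Special K\"ahler manifolds}, Comm. Math. Phys. 203 (1999).

\bibitem[Fu]{Fu} A. Fujiki, \emph{Hyperk\"ahler structure on the moduli space of flat bundles}, Lecture Notes in Math. 1468 (1991).

\bibitem[FF]{FF} O. Fujino, T. Fujisawa, \emph{Variations of mixed Hodge structure and semipositivity theorems}, Publ. RIMS 50 (2014).

\bibitem[GM]{GM} W. Goldman, J. Millson, \emph{The deformation theory of representations of fundamental groups of compact K\"ahler manifolds}, Publ. Math. IH\'ES 67 (1988).

\bibitem[HL]{HL} S. He, J. Liu, \emph{On the spectral variety for rank two Higgs bundles}, arXiv:2310.18934.

\bibitem[HLZ]{HLZ} S. He, J. Liu, S. Zhang, \emph{Local obstructions to the surjectivity of spectral morphisms}, arXiv:2609.17139.

\bibitem[Hi1]{Hi1} N. Hitchin, \emph{The self-duality equations on a Riemann surface}, Proc. London Math. Soc. 55 (1987).

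\bibitem[Hi2]{Hi2} N. Hitchin, \emph{Stable bundles and integrable systems}, Duke Math. J. 54 (1987).

\bibitem[Iz]{Iz} S. Izumi, \emph{A measure of integrity for local analytic algebras}, Publ. RIMS 21 (1985).

\bibitem[Ka]{Ka} Y. Kawamata, \emph{Characterization of abelian varieties}, Compositio Math. 43 (1981).

\bibitem[Ko1]{Ko1} J. Koll\'ar, \emph{Higher direct images of dualizing sheaves I}, Ann. of Math. 123 (1986).

\bibitem[Ko2]{Ko2} J. Koll\'ar, \emph{Lectures on resolution of singularities}, Princeton Univ. Press, 2007.

\bibitem[KM]{KM} J. Koll\'ar, S. Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Univ. Press, 1998.

\bibitem[La]{La} G. Laumon, \emph{Un analogue global du c\^one nilpotent}, Duke Math. J. 57 (1988).

\bibitem[LZ]{LZ} C. Li, Z. Zhou, \emph{Minimal log discrepancy and orbifold curves}, arXiv:2502.11847.

\bibitem[Liu]{Liu} Z. Liu, \emph{Smoothness criterion for Fano orbifolds and bases of Lagrangian fibrations}, arXiv:2610.20496.

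\bibitem[OAI]{OAI} OpenAI, \emph{Projective-space bases of Lagrangian fibrations}, preprint, 2026, github.com/openai/math.

\bibitem[PW1]{PW1} A. Patel, D. Weissmann, \emph{Stratifying moduli spaces of Higgs bundles and the Hitchin morphism}, arXiv:2601.08597.

\bibitem[PW2]{PW2} A. Patel, D. Weissmann, \emph{The Hitchin morphism for K-trivial varieties}, arXiv:2604.03217.

\bibitem[Sc]{Sc} W. Schmid, \emph{Variation of Hodge structure: the singularities of the period mapping}, Invent. Math. 22 (1973).

\bibitem[Se]{Se} A. Seidenberg, \emph{Derivations and integral closure}, Pacific J. Math. 16 (1966).

\bibitem[Si1]{Si1} C. Simpson, \emph{Higgs bundles and local systems}, Publ. Math. IH\'ES 75 (1992).

\bibitem[Si2]{Si2} C. Simpson, \emph{Moduli of representations of the fundamental group of a smooth projective variety II}, Publ. Math. IH\'ES 80 (1994).

\bibitem[Si3]{Si3} C. Simpson, \emph{The Hodge filtration on nonabelian cohomology}, Proc. Sympos. Pure Math. 62, Part 2 (1997).

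\bibitem[Ve]{Ve} M. Verbitsky, \emph{Hypercomplex varieties}, Comm. Anal. Geom. 7 (1999).

\end{thebibliography}

\end{document}
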